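\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\F}{\mathbb F}
\newcommand{\Fb}{\overline{\mathbb F}_p}
\newcommand{\one}{\mathbf 1}
\newcommand{\PG}{\operatorname{PG}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}

\title{Large Maximal Partial Spreads over Prime Fields:\\ Structure and the Sharp Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A partial spread of $\PG(3,q)$ is a set of pairwise disjoint lines, and it is a spread if it has $q^2+1$ members. Bruen and Thas conjectured in 1976 that a maximal partial spread which is not a spread has at most $q^2-q+2$ lines. Heden found a counterexample for $q=7$. We prove the conjecture for every sufficiently large prime $q=p$. The bound is attained, and it improves the bound $p^2-(p+1)/2$ given by Blokhuis's theorem on blocking sets. We also determine the form of the set of uncovered points in the extremal case. The main step writes this set as an integer combination of lines, using a degree bound for its profiles along lines and a second-moment identity for integer-valued functions. The threshold for $p$ is not made explicit.
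\end{abstract}

\section{Introduction}
A \emph{partial spread} of $\PG(3,q)$ is a set of pairwise disjoint lines. If it has $q^2+1-\delta$ lines, then $\delta\ge0$ is its \emph{deficiency}, and it is a \emph{spread} when $\delta=0$. It is \emph{maximal} if no line can be added. The least positive deficiency of a maximal partial spread has been studied since Mesner \cite{Mesner}, who proved $\delta\ge\sqrt q+1$. Bruen \cite{Bruen71} constructed maximal partial spreads of deficiency $q-1$ for all odd $q>3$. Bruen and Thas \cite{BT} conjectured that no smaller positive deficiency occurs.

For a prime $q=p$, Blokhuis's theorem \cite{Blokhuis} yields $\delta\ge(p+3)/2$. Heden \cite{Heden} found an example of deficiency $5$ in $\PG(3,7)$, which attains this bound and refutes the conjecture for $q=7$. We show that only finitely many primes can be exceptions.

\begin{theorem}[Sharp bound]\label{thm:main}
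There is a constant $p_0$ such that, for every prime $p\ge p_0$, the largest size of a maximal partial spread of $\PG(3,p)$ that is not a spread is $p^2-p+2$.
\end{theorem}

The points not covered by a partial spread are its \emph{holes}. In $\PG(3,p)$ there are $\delta(p+1)$ of them. A plane has $\delta$ holes if it contains a line of the partial spread, and $\delta+p$ holes otherwise. These two facts are all that we use.

\begin{theorem}[Structure of the holes]\label{thm:holes}
Let $p\ge p_0$ be prime and $1\le\delta\le p-1$. Let $H$ be a set of $\delta(p+1)$ points of $\PG(3,p)$ that meets every plane in $\delta$ or $\delta+p$ points. Then one of the following holds.
\begin{enumerate}
\item $H$ is a union of $\delta$ pairwise disjoint lines.
\item $\delta=p-1$, and there are skew lines $m_1,m_2$ and a bijection $\varphi:m_1\to m_2$ such that
\[
 H=\Bigl(\bigcup_{x\in m_1}\langle x,\varphi(x)\rangle\Bigr)\setminus(m_1\cup m_2).
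\]
\end{enumerate}
\end{theorem}

The holes of a maximal partial spread contain no line. Theorem~\ref{thm:holes} therefore gives the upper bound in Theorem~\ref{thm:main}, and Bruen's examples attain it. It also shows that the holes of every maximal partial spread of size $p^2-p+2$ are of the second type.

The result has a matrix form. A set of $2\times2$ matrices with invertible differences defines a partial spread, consisting of the graphs of the matrices and the subspace $0\oplus\F_p^2$. This gives the following.

\begin{corollary}
For every prime $p\ge p_0$, a set of at least $p^2-p+2$ matrices in $\F_p^{2\times2}$ with pairwise invertible differences is contained in such a set of $p^2$ matrices.
\end{corollary}

\subsection{Relation to earlier work}
The classical bounds come from a single plane. In a maximal partial spread of small deficiency, the holes in a plane with $\delta+p$ holes form a nontrivial blocking set \cite{Bruen75}. Such a set has at least $3(p+1)/2$ points \cite{Blokhuis}. The resulting inequality $\delta\ge(p+3)/2$ is the best bound for general primes that we know of. Blocking sets of size $3(p+1)/2$ exist for every odd $p$, so their size alone cannot give more. Metsch and Storme \cite{MS} and Govaerts and Storme \cite{GS} developed this approach for other orders and for higher dimensions. The strong cylinder conjecture, recently proved in \cite{DLZ,Sziklai}, concerns affine sets of exactly $p^2$ points under a similar divisibility condition. It is not used here.

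Our method adapts two steps of Wang's classification of planar sets with four special directions \cite{Wang}, which builds on \cite{KS,GKS}. First, an incidence identity reduced modulo $p$ forces certain profiles to have low degree \cite[Lemma~3.2]{Wang}. The counterpart here is Lemma~\ref{lem:descent}. Second, two moments of an integer-valued function decide whether it is Boolean, since $y(y-1)\ge0$ on the integers \cite[Proposition~5.1]{Wang}. We use a stable form of this, Lemma~\ref{lem:criterion}, to retain the blocking property after many lines have been subtracted from $H$.

The auxiliary tools also have precedents. Lemma~\ref{lem:curve} is a Cayley--Bacharach argument whose Hilbert function estimate is a special case of one by Chardin and Philippon \cite{CP}; see Couvreur \cite{Couvreur} for related arguments about codes. Lemma~\ref{lem:SV} follows St\"ohr and Voloch \cite{SV}. Asgarli, Ghioca and Yip \cite{AGY} showed that irreducible nonlinear curves of small degree do not give blocking sets, and Entin \cite{Entin} determined the statistics of their line sections. Lemma~\ref{lem:block} allows, in addition, arbitrary subsets of two lines.

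\subsection{Organization}
Section~\ref{sec:moments} contains the counting identities, and Section~\ref{sec:curves} the algebraic geometry of dependent point sets. In Section~\ref{sec:descent} we subtract lines from $H$ until the remainder lies on a surface of bounded degree. Sections~\ref{sec:bounded} and~\ref{sec:surface} treat that surface. Section~\ref{sec:classification} completes the proof of Theorem~\ref{thm:holes}.

\section{Residuals and their moments}\label{sec:moments}
Throughout, $p$ is a sufficiently large prime and $H$ is as in Theorem~\ref{thm:holes}, so $|H|<p^2$. We call the points of $H$ holes, and a plane \emph{rich} if it has $\delta+p$ holes. Forms, curves and surfaces are taken over $\Fb$, and \emph{rational} means defined over $\F_p$. Sums run over rational points, lines and planes. Forms are evaluated at fixed representatives in $\F_p^4$. We fix
\[
 \kappa=10^{-6},\qquad s_0=7\kappa^{-2}.
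\]

A \emph{weighting} $c$ assigns an integer $c_\ell$ to each rational line $\ell$. Define its \emph{residual} $w_c$, the \emph{dual residual} $w_c^*$ on planes, and an integer $d_c$ by
\[
 w_c=\one_H-\sum_\ell c_\ell\one_\ell,\qquad
 w_c^*(\pi)=\one_{\text{rich}}(\pi)-\sum_{\ell\subset\pi}c_\ell,\qquad
 d_c=\delta-\sum_\ell c_\ell .
\]
We omit the subscript when $c$ is clear. We write $w(X)=\sum_{x\in X}w(x)$, and $\|\cdot\|$ denotes the sum of absolute values.

\begin{lemma}[Incidence and variance]\label{lem:incidence}
For every weighting, every line $m$ and every point $x$,
\begin{gather}
 \sum_{\pi\supset m}w^*(\pi)=w(m),\qquad
 \sum_{\pi\ni x}w^*(\pi)=d+pw(x),\label{eq:incidence}\\
 \sum_\pi w^*(\pi)=\sum_yw(y)=d(p+1),\qquad
 \sum_\pi w^*(\pi)^2=\sum_yw(y)^2.\label{eq:moments}
\end{gather}
\end{lemma}
\begin{proof}
The definitions give $\sum_yw(y)=d(p+1)$ and
\begin{equation}\label{eq:plane}
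 w(\pi)=d+pw^*(\pi).
\end{equation}
Summing $w(\pi)$ over the planes through $m$, over the planes through $x$, and over all $(p+1)(p^2+1)$ planes gives, respectively,
\[
 d(p+1)+pw(m),\qquad d(p+1)^2+p^2w(x),\qquad d(p+1)(p^2+p+1).
\]
Comparison with \eqref{eq:plane} proves the three linear identities. Two distinct points lie in $p+1$ planes, so $\sum_\pi w(\pi)^2=d^2(p+1)^3+p^2\sum_yw(y)^2$. By \eqref{eq:plane}, the same sum equals $d^2(p+1)^3+p^2\sum_\pi w^*(\pi)^2$.
\end{proof}

The \emph{defect} $E(w)=\sum_xw(x)(w(x)-1)$ measures how far $w$ is from being Boolean.

\begin{lemma}[Stable moment criterion]\label{lem:criterion}
If $w^*(\pi)>0$, then all but at most $E(w)/2$ lines of $\pi$ contain a point at which $w$ is positive.
\end{lemma}
\begin{proof}
By \eqref{eq:moments}, $E(w)=\sum_{\pi'}w^*(\pi')(w^*(\pi')-1)$. Every term is nonnegative, and a plane with $w^*<0$ contributes at least $2$. Hence there are at most $E(w)/2$ such planes. If $w\le0$ on a line $m\subset\pi$, then \eqref{eq:incidence} shows that $m=\pi\cap\pi'$ for one of these planes $\pi'$.
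\end{proof}

A line is \emph{long} if it has at least $3p/4$ holes.

\begin{lemma}[Long lines]\label{lem:long}
Every point lies on at most five long lines. Consequently, if $c=\one_\cM+c'$ with $\cM$ a set of long lines and $\|c'\|\le p/1000$, then $w_c$ vanishes wherever it is divisible by $p$.
\end{lemma}
\begin{proof}
Apply \eqref{eq:incidence} with $c=0$. A long line lies in at least $3p/4$ rich planes, and a point lies in fewer than $2p$. A plane has fewer than $2p$ holes, so it contains at most two long lines. If $t$ long lines pass through a point, then $3pt/4<4p$, so $t\le5$. The second assertion follows because $|w_c|\le6+p/1000<p$.
\end{proof}

\begin{lemma}[Power sums]\label{lem:power}
For every weighting and every form $F$ of degree $p-1$, we have $\sum_xw(x)F(x)=0$ in $\Fb$.
\end{lemma}
\begin{proof}
For nonzero $\xi\in\F_p^4$, the sum $\sum_xw(x)(\xi\cdot x)^{p-1}$ is congruent to the total of $w$ outside a plane. By \eqref{eq:plane} this is divisible by $p$. As a polynomial in $\xi$, the sum has degree less than $p$ and vanishes on $\F_p^4$, so its coefficients vanish. No multinomial coefficient of order $p-1$ is divisible by $p$, so the assertion holds for every monomial $F$.
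\end{proof}

\section{Dependent sets and their supporting curves}\label{sec:curves}
Call a nonempty set $A\subseteq\PG(3,p)$ \emph{$D$-dependent} if no form of degree $D$ vanishes at all but exactly one of its points. Let $\sigma$ be a form of degree $s<p$ and $w$ a residual. Lemma~\ref{lem:power}, applied to the multiples of $\sigma$, shows that
\begin{equation}\label{eq:A}
 A=\{x:\sigma(x)\ne0,\ p\nmid w(x)\}
\end{equation}
is empty or $(p-1-s)$-dependent.

\begin{lemma}[Common factor]\label{lem:gcd}
Let $A$ be a set of fewer than $\binom{k+3}{3}$ points, $k\ge1$. The greatest common divisor of the forms of degree $k$ vanishing on $A$ has degree at most $6|A|/k^2$.
\end{lemma}
\begin{proof}
Let $s\le k$ be its degree. These forms make up a space of dimension at least $\binom{k+3}3-|A|$ and at most $\binom{k-s+3}3$. Therefore
\[
 |A|\ge\sum_{i=0}^{s-1}\binom{k-i+2}{2}\ge\frac{s}{k+1}\binom{k+3}{3}\ge\frac{sk^2}{6}.\qedhere
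\]
\end{proof}

In the next two lemmas, $Y$ is the complete intersection scheme of two coprime forms of degree $k$, where $1\le k<p$. By the Koszul resolution, $H^1(\cO_Y(j))=0$ for $j>2k-4$, and every section of $\cO_Y(j)$ is the restriction of a form. Since $\dim Y=1$, the vanishing of $H^1$ passes to quotient sheaves.

\begin{lemma}[Supporting curve]\label{lem:curve}
Let $A\subseteq Y$ be $D$-dependent, with $D>4k$. Then $A$ lies on a reduced curve $\Gamma\subseteq Y$ such that
\[
 |A|\ge(D-4k)\deg\Gamma.
\]
\end{lemma}
\begin{proof}
Put $r=D-2k$, and let $I$ be the space of forms of degree $r$ vanishing on $A$. Let $\Gamma$ be the union of those irreducible components of $Y$ on which all members of $I$ vanish.

Suppose that $x\in A\setminus\Gamma$. A general $h\in I$ vanishes on no component through $x$. Thus $x$ is an isolated point of the scheme $Z=Y\cap\{h=0\}$, which contains $A$. The twisted ideal sheaf $\mathcal I_{Z/Y}(D)$ is a quotient of $\cO_Y(2k)$, so its $H^1$ vanishes. Hence every section of $\cO_Z(D)$ comes from a form. In particular, some form of degree $D$ is nonzero at $x$ and vanishes at all other points of $Z$. This contradicts dependence, so $A\subseteq\Gamma$.

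Let $K=\deg\Gamma$ and let $h_\Gamma$ be the Hilbert function of $\Gamma$. The same forms of degree $r$ vanish on $A$ and on $\Gamma$, so $|A|\ge h_\Gamma(r)$. A general plane meets $\Gamma$ in $K$ distinct points. They lie in a plane complete intersection of type $(k,k)$, so they impose independent conditions in every degree $j\ge2k-2$. For these $j$ we obtain $h_\Gamma(j)-h_\Gamma(j-1)\ge K$. Summing gives $h_\Gamma(r)\ge K(r-2k)$.
\end{proof}

\begin{lemma}[Points on a component]\label{lem:SV}
Let $C$ be a reduced irreducible component of $Y$, of degree $e$. If $C$ is not a rational line, it has at most $e(p/2+2k+1)$ rational points.
\end{lemma}
\begin{proof}
A line that is not rational has at most one rational point, so assume that $C$ is not a line. From $H^1(\cO_C(2k))=0$ we get $1\le h^0(\cO_C(2k))=2ke+1-p_a(C)$. Hence the normalization of $C$ has genus $\gamma\le2ke$.

Let $X=(X_0,\dots,X_3)$ be the coordinate functions on $C$, scaled so that one equals $1$. Put $X^{(p)}=(X_0^p,\dots,X_3^p)$, and let a prime denote differentiation with respect to a separating variable. Neither $X'$ nor $X^{(p)}$ is proportional to $X$. We claim that
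\[
 W=X\wedge X^{(p)}\wedge X'\ne0 .
\]
Otherwise $X^{(p)}=aX+bX'$ for rational functions $a,b$ on $C$. Let $F$ be either equation of $Y$, and write $F(X+\lambda X^{(p)})=\sum_jF_j\lambda^j$. Since $(X^{(p)})'=0$, the chain rule and Euler's identity give
\[
 bF_j'=(j+1)F_{j+1}-a(k-j)F_j\qquad(0\le j<k).
\]
As $F_0=0$ and $k<p$, every $F_j$ vanishes. So a general point of $C$ lies on a line contained in $Y$. There are finitely many such lines, so $C$ is one of them. This contradiction proves the claim.

A nonzero coordinate of $W$ defines a section of $\omega\otimes\cO(p+2)$ on the normalization, and so has $2\gamma-2+(p+2)e$ zeros. Consider a place above a rational point $x$, with local parameter $t$. We may rescale so that $X=x+tv(t)$, with $x\in\F_p^4$ and $v$ regular. Then $X^{(p)}\equiv x\pmod{t^2}$, and
\[
 W\equiv tv\wedge x\wedge(v+tv')\equiv0\pmod{t^2}.
\]
Twice the number of rational points is therefore at most $4ke+(p+2)e$.
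\end{proof}

\section{Subtracting lines outside a surface}\label{sec:descent}
For a surface $\Sigma$, possibly empty, put $N_\Sigma(w)=\sum_{x\notin\Sigma}|w(x)|$.

\begin{lemma}[Degree bound and descent]\label{lem:descent}
Let $\Sigma=\{\sigma=0\}$, where $\sigma$ is a nonzero form of degree $s\le s_0$. Let $c$ be a weighting with $\|c\|\le3p/2$ and $N_\Sigma(w_c)\le10^{-4}p^2$. There is a weighting $c'$, supported on lines not contained in $\Sigma$, such that $\|c'\|\le2N_\Sigma(w_c)/p$ and $p$ divides $w_{c+c'}$ outside $\Sigma$.
\end{lemma}
\begin{proof}
Assume only that $\|c\|\le2p-1$ and $N_\Sigma(w)\le10^{-4}p^2$, and that the set $A$ in \eqref{eq:A} is nonempty. We show that changing one coefficient $c_\ell$ by $\pm1$, with $\ell\not\subset\Sigma$, lowers $N_\Sigma(w)$ by at least $p/2$. The lemma then follows by iteration.

Take $k=\lfloor p/20\rfloor$. Since $|A|\le10^{-4}p^2<k^2/6$, Lemma~\ref{lem:gcd} provides two coprime forms of degree $k$ vanishing on $A$. By Lemma~\ref{lem:curve}, $A$ lies on a curve $\Gamma$ of degree $K$ with $|A|\ge0.79Kp$. In particular $K\le p/7000$. By Lemma~\ref{lem:SV}, some component of $\Gamma$ is a rational line $\ell$ with at least $0.79p$ points of $A$.

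Let $u$ be the product of the equations of general cones over the other components. It has degree less than $K$, vanishes on $A\setminus\ell$, and is not identically zero on $\ell$. Put $e=\deg(\sigma u)<p/1000$. By Lemma~\ref{lem:power}, the restriction of $w\sigma u$ to the $p+1$ points of $\ell$ is orthogonal to all binary forms of degree $p-1-e$. Binary forms of degree $e$ have the same property, because a form of degree $p-1$ sums to zero on $\ell$. The two spaces of forms have dimensions $p-e$ and $e+1$, so they are orthogonal complements. Hence there is a binary form $\phi$ of degree $e$ with
\[
 w(x)\sigma(x)u(x)=\phi(x)\qquad(x\in\ell).
\]

Every other line meets $\ell$ at most once, so
\begin{equation}\label{eq:small}
 \sum_{x\in\ell}|w(x)+c_\ell|\le p+1+\|c\|\le3p.
\end{equation}
Thus $|w+c_\ell|\le6$ at $4p/7$ or more points of $\ell$. Some integer $a$ with $|a+c_\ell|\le6$ is therefore the value of $w$ at $p/23$ or more points. Since $p/23>e$, we get $\phi=a\sigma u$ on $\ell$.

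It follows that $w\equiv a\pmod p$ at all points of $\ell$ where $\sigma u\ne0$. This excludes at most $e$ points, and $\ell$ has more than $e$ points of $A$, so $a\ne0$. By \eqref{eq:small}, the congruence is an equality with at most three exceptions. Adding the sign of $a$ to $c_\ell$ lowers $N_\Sigma(w)$ by at least $p+1-2(e+3)\ge p/2$.
\end{proof}

\begin{proposition}\label{prop:outside}
There are a rational surface $\Sigma$ of degree at most $s_0$, possibly empty, and a weighting $c=\one_\cM+c'$ with the following properties.
\begin{enumerate}
\item $\cM$ is a set of at most $1.01p$ long lines, and $\|c'\|\le42\kappa p$.
\item No line in the support of $c$ is contained in $\Sigma$.
\item $w_c$ vanishes outside $\Sigma$.
\end{enumerate}
\end{proposition}
\begin{proof}
Put $k=\lfloor\kappa p\rfloor$, and let $\sigma$ be the greatest common divisor of the forms of degree $k$ vanishing on $H$. It may be taken over $\F_p$, and its degree $s$ is at most $s_0$ by Lemma~\ref{lem:gcd}. Let $\Sigma=\{\sigma=0\}$ and $A=H\setminus\Sigma$. If $A$ is empty, take $c=0$.

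Otherwise $A$ is $(p-1-s)$-dependent, and two coprime forms of degree $k-s$ vanish on it. Lemma~\ref{lem:curve} gives a curve $\Gamma\supseteq A$ of degree $K$ with $|A|\ge(1-5\kappa)K(p+1)$. As $|A|<p^2$,
\[
 K\le1.01p,\qquad \Delta:=K(p+1)-|A|\le5.1\kappa p^2 .
\]

Let $\cM$ consist of the components of $\Gamma$ that are lines with at least $3p/4$ points of $A$. These lines are long and are not contained in $\Sigma$. Let $n$ be the number of points of $A$ on none of them. By Lemma~\ref{lem:SV}, $n\le\frac34(K-|\cM|)p$. Therefore
\[
 0\le|\cM|(p+1)-(|A|-n)=\Delta-\bigl((K-|\cM|)(p+1)-n\bigr)\le\Delta-n/3 .
\]
Outside $\Sigma$, the positive part of the residual of $\one_\cM$ has mass $n\le3\Delta$. The negative part has mass at most $|\cM|(p+1)-(|A|-n)\le\Delta$. So this residual has $N_\Sigma\le4\Delta\le21\kappa p^2$. Lemma~\ref{lem:descent} supplies $c'$, and Lemma~\ref{lem:long} turns divisibility by $p$ into vanishing.
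\end{proof}

\section{Curves and surfaces of bounded degree}\label{sec:bounded}
The two lemmas of this section do not involve $H$. The first relies on two standard facts.

A nonlinear irreducible plane curve of degree less than $p$ is reflexive; see \cite{Hefez}. In particular, it has finitely many flexes, its Gauss map is birational, and it is the dual of its dual curve.

We also need Chebotarev's theorem \cite[Proposition~6.4.8]{FJ}. Let $L/\F_p(z)$ be Galois with group $G$. Let $G_0$ be the subgroup fixing the constants of $L$, and $G_1$ the coset acting on them as Frobenius. If $S\subseteq G_1$ is invariant under conjugation, then $p|S|/|G_0|+O(\sqrt p)$ unramified rational places have their Frobenius class in $S$. The implied constant depends only on $|G|$ and the genus of $L$.

\begin{lemma}[Failure to block]\label{lem:block}
For every $0<\eta\le1$ there is $\beta(\eta)>0$ such that the following holds for all large $p$. Let $C$ be a plane curve over $\F_p$ of degree at most $s_0$, possibly empty, that contains at most two rational lines. Let $B\subseteq C(\F_p)$ omit at least $\eta p$ rational points of each such line. Then at least $\beta(\eta)p^2$ rational lines of the plane miss $B$.
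\end{lemma}
\begin{proof}
Implied constants may depend on $\eta$. Choose distinct rational lines $\ell_1,\ell_2$ that include those of $C$. Let $C_0$ be the union of the irreducible components of $C$ that are defined over $\F_p$ and have degree at least two. The components not defined over $\F_p$ have $O(1)$ rational points, which lie on $O(p)$ rational lines.

Let $A_i$ be the set of rational points of $\ell_i$ outside $B\cup C_0\cup(\ell_1\cap\ell_2)$. Then $|A_i|\ge\eta p/2$. It suffices to find a positive multiple of $p^2$ pairs $(a,b)\in A_1\times A_2$ such that the line $ab$ misses $C_0(\F_p)$. We may assume that $C_0$ is nonempty.

Call a line over $\Fb$ \emph{transversal} if it meets $C_0$ in $\deg C_0$ distinct points. Call it a \emph{simple tangent} of a component $Z$ if it meets $C_0$ in exactly $\deg C_0-1$ points, all smooth on $C_0$, and the double intersection lies on $Z$. By reflexivity, the duals $Z^*$ of the components are distinct irreducible curves of degree between $2$ and $s_0^2$. By B\'ezout's theorem, all but $O(1)$ points of $Z^*$ are simple tangents. Likewise, only $O(1)$ non-transversal lines pass through any point that is not a singular point of $C_0$.

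The points $b\in\ell_2$ correspond to the lines through the point $\ell_2^*$ of the dual plane. The multiplicity of $Z^*$ at $\ell_2^*$ is less than its degree. Hence, for all but $O(1)$ points $b\in A_2$, each $Z$ has a simple tangent through $b$ other than $\ell_2$. Fix one, and let $a_Z(b)$ be its intersection with $\ell_1$. This is not a singular point of $C_0$, so the line $a_Z(b)b'$ is transversal for all but $O(1)$ points $b'\in A_2$.

Choose $t$ with $(1-3^{-s_0})^t\le\eta/8$. Call $(b_1,\dots,b_t)\in A_2^t$ \emph{good} if all $a_Z(b_i)$ are defined and all lines $a_Z(b_i)b_j$ with $i\ne j$ are transversal. All but $O(p^{t-1})$ tuples are good. Fix a good tuple.

Projection from $b_i$ makes $C_0$ a separable cover of $\ell_1$. Let $\Omega_i$ be its geometric generic fiber, and let $L$ be the common splitting field of the $t$ covers. The group $G$ acts faithfully on the disjoint union $\Omega$ of the $\Omega_i$. Its order is bounded and prime to $p$, and there are $O(1)$ branch points. So the genus of $L$ is bounded.

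The inertia group at $a_Z(b_i)$ is generated by a transposition of $\Omega$ whose two moved points lie in the part of $\Omega_i$ belonging to $Z$. The group $G_0$ is transitive on this part. Let $N$ be generated by all transpositions in $G_0$. Then $N$ is normal in $G$, and it is the product of the symmetric groups on its orbits. Each orbit has at least two elements and lies in one $\Omega_i$.

Fix $g\in G_1$ and choose $n\in N$ uniformly. If $g$ moves an $N$-orbit, then $gn$ has no fixed point in it. On the orbits that $g$ preserves, $gn$ induces independent uniform permutations, each without fixed points with probability at least $1/3$. So the probability that $gn$ has a fixed point in every $\Omega_i$ is at most $(1-3^{-s_0})^t\le\eta/8$.

For all but $O(1)$ rational points $a\in\ell_1$, the fixed points of Frobenius on $\Omega_i$ correspond to the points of $C_0(\F_p)$ on $ab_i$. By Chebotarev's theorem, there are at most $\eta p/4$ points $a$ for which all $t$ lines $ab_i$ meet $C_0(\F_p)$. Hence at least $\eta p/4$ points $a\in A_1$ have some $ab_i$ missing $C_0(\F_p)$. Averaging over the good tuples, which are at least half of all tuples, gives at least $\eta p|A_2|/(8t)\ge\eta^2p^2/(16t)$ suitable pairs. We may take $\beta(\eta)=\eta^2/(20t)$.
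\end{proof}

\begin{lemma}[Lines on a surface]\label{lem:lines}
Let $X$ be a reduced surface over $\F_p$ of degree at most $s_0$, no irreducible component of which is a plane or a cone. Let $\cL$ be its set of rational lines. Then:
\begin{enumerate}
\item $|\cL|=O(p)$, and only $O(1)$ lines lie on two components;
\item apart from pairs taken from opposite reguli of a quadric component, $O(p^{5/3})$ pairs of lines of $\cL$ meet;
\item $O(p^{5/3})$ planes contain three lines of $\cL$.
\end{enumerate}
\end{lemma}
\begin{proof}
The lines through a point on a component of degree $e$ form the zero set in $\mathbb P^2$ of forms of degree at most $e$. This set is finite, since the component is not a cone, and so has at most $e^2$ elements. Thus every point lies on $O(1)$ lines of $X$. As $|X(\F_p)|=O(p^2)$, we get $|\cL|=O(p)$. B\'ezout's theorem gives the rest of (1).

A line meets a component not containing it in $O(1)$ points, and so meets $O(1)$ lines of that component. For (2) it therefore suffices to count meeting pairs on one component $Z$ of degree at least three. We claim that any three lines of $Z$ are met simultaneously by only $O(1)$ lines of $Z$. If the three are pairwise skew, their transversals lie on a quadric different from $Z$, and B\'ezout's theorem applies. If two of them meet, every transversal passes through their common point or lies in their plane. This proves the claim, and the theorem of K\H ov\'ari, S\'os and Tur\'an \cite{KST} now gives $O(|\cL|^{5/3})$ meeting pairs.

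Three coplanar lines cannot lie on one smooth quadric. So they include either a pair counted in (2) or a line on two components. This proves (3).
\end{proof}

\section{Subtracting lines on the surface}\label{sec:surface}

\begin{proposition}\label{prop:small}
There is a weighting $c=\one_\cM+c'$, with $\cM$ a set of at most $1.01p$ long lines and $\|c'\|\le42\kappa p$, such that $\|w_c\|\le10^{-4}p^2$.
\end{proposition}
\begin{proof}
Take $\Sigma$ and $c$ from Proposition~\ref{prop:outside}. Outside $\Sigma$ we have $\one_H=\sum c_\ell\one_\ell$, and every line in the support of $c$ has at most $s_0$ points on $\Sigma$.

Suppose first that $c_m<0$ for some line $m$. Every point of $m\setminus\Sigma$ then lies on a line of positive weight. Hence $\sum c_\ell\ge p+1-s_0-42\kappa p$, and \eqref{eq:moments} gives $\sum_xw_c(x)\le42\kappa p^2+O(p)$. The negative part of $w_c$ has mass at most $s_0\|c\|=O(p)$. So $c$ itself has the required properties.

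Now suppose that $c\ge0$. Then $c$ is the indicator of a set $\cM_0$ of $O(p)$ lines. Each has at most $s_0$ non-holes, and two of them can meet only on $\Sigma$. We enlarge $\cM_0$ by lines of $\Sigma$.

Let $X$ be the union of the components of $\Sigma$ that are neither planes nor cones. Let $\cL$ be its set of rational lines, and fix an absolute constant $C_1\ge1$ with $|\cL|\le C_1p$. Define
\[
 \eta_0=\frac{\kappa}{s_0},\qquad
 \eta_{j+1}=\min\Bigl\{\frac{\eta_j}2,\ \frac{\beta(\eta_j)}{4C_1},\ \frac{\kappa}{C_1}\Bigr\}.
\]
By the pigeonhole principle, there is $i<\lceil C_1/\kappa\rceil$ such that at most $\kappa p$ lines $\ell\in\cL$ satisfy
\begin{equation}\label{eq:window}
 \eta_{i+1}p<|\ell\setminus H|\le\eta_ip .
\end{equation}
Let $\cL_1$ consist of the lines of $\cL$ that lie on only one component of $X$ and have at most $\eta_{i+1}p$ non-holes. On each quadric component, choose a regulus containing at least as many lines of $\cL_1$ as the opposite one, and discard the lines of the opposite regulus. Call the remaining set $\cL_2$.

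Put $\cM=\cM_0\cup\cL_2$, which is a set of long lines. Let $w$ be the residual of $\one_\cM$, and let $B=\{x:w(x)>0\}$. Then $B\subseteq H\cap\Sigma$, and $B$ misses every line of $\cM$.

A point on $j$ lines of $\cM$ contributes $j(j-1)$ to the defect if it is a hole, and $j(j+1)$ otherwise. So $E(w)/2$ is the number of meeting pairs in $\cM$ plus $\sum_{\ell\in\cM}|\ell\setminus H|$. Each line of $\cM_0$ meets $O(1)$ lines of $\cM$, by Lemma~\ref{lem:long}. Lemma~\ref{lem:lines} bounds the meeting pairs within $\cL_2$. Therefore
\begin{equation}\label{eq:defect}
 E(w)/2\le C_1\eta_{i+1}p^2+O(p^{5/3})\le\min\{\beta(\eta_i)/2,\ 2\kappa\}\,p^2 .
\end{equation}

We next count the planes with $w^*>0$. They are all rich. Let $F$ be the set of holes on the plane components of $\Sigma$, so that $|F|=O(p)$. Set aside the following rich planes.
\begin{enumerate}
\item Those with more than $\sqrt p$ points of $F$. Each point lies in fewer than $2p$ rich planes, so there are $O(p^{3/2})$ of these.
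\item Those through the vertex of a nonplanar cone component of $\Sigma$, or through a line on two components of $X$. There are $O(p)$ of these.
\item Those containing three lines of $\cL$. There are $O(p^{5/3})$ of these.
\item Those containing a line of $\cL$ that satisfies \eqref{eq:window}. There are at most $\kappa p(p+1)$ of these.
\end{enumerate}

Let $\pi$ be any other plane with $w^*(\pi)>0$, and let $C$ be its intersection with the nonplanar components of $\Sigma$. Every line on a nonplanar irreducible cone passes through its unique vertex. So the rational lines of $C$ belong to $\cL$, and there are at most two of them. By Lemma~\ref{lem:criterion} and \eqref{eq:defect}, the number of lines of $\pi$ missing $B\cap C$ is at most
\[
 \beta(\eta_i)p^2/2+\sqrt p\,(p+1)<\beta(\eta_i)p^2 .
\]
By Lemma~\ref{lem:block}, $\pi$ contains a line $\ell\in\cL$ with $|\ell\setminus B|<\eta_ip$.

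This line belongs to $\cL_1$, because $\pi$ was not set aside. It is not in $\cL_2$, because it meets $B$. So $\ell$ was discarded from some quadric. It meets the retained lines of that quadric in distinct points outside $B$. Hence fewer than $\eta_ip$ lines of that quadric were retained, and by our choice fewer than $\eta_ip$ were discarded. Over all quadrics there are thus at most $s_0\eta_0p=\kappa p$ possibilities for $\ell$, and at most $\kappa p(p+1)$ for $\pi$.

Altogether, at most $3\kappa p^2$ planes have $w^*>0$. Since $w^*\le1$, identity \eqref{eq:moments} gives $\sum_xw(x)\le3\kappa p^2$. Every integer $y$ satisfies $|y|\le y+y(y-1)$, so \eqref{eq:defect} yields
\[
 \|w\|\le3\kappa p^2+E(w)\le7\kappa p^2 .
\]
Finally, $|\cM|=\delta-\sum_xw(x)/(p+1)\le1.01p$. The weighting $\one_\cM$ has the required properties.
\end{proof}

\begin{corollary}[Decomposition into lines]\label{cor:decomposition}
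There is a weighting $c$ with $\one_H=\sum_\ell c_\ell\one_\ell$ whose negative coefficients have total absolute value at most $p/1000$.
\end{corollary}
\begin{proof}
Apply Lemma~\ref{lem:descent} with $\sigma=1$ to the weighting of Proposition~\ref{prop:small}. The result differs from $\one_\cM$ by a weighting of norm at most $(42\kappa+2\cdot10^{-4})p<p/1000$. Its residual is divisible by $p$, and so vanishes by Lemma~\ref{lem:long}.
\end{proof}

\section{The classification}\label{sec:classification}

\begin{proof}[Proof of Theorem~\ref{thm:holes}]
Take $c$ as in Corollary~\ref{cor:decomposition}. Call a line positive or negative according to the sign of its weight. Let $\nu\le p/1000$ be the total absolute weight of the negative lines. Since $w_c=0$, Lemma~\ref{lem:incidence} gives $d_c=0$ and $w_c^*=0$. So the total positive weight is
\[
 P=\delta+\nu\le p-1+\nu,
\]
and the weights of the lines through any point, or in any plane, sum to $0$ or $1$.

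If $\nu=0$, then $H$ is a union of $\delta$ disjoint lines. Assume that $\nu>0$. Each point on a line of weight at least $2$ would lie on a negative line, which is impossible as $\nu<p+1$. Similarly, a line of weight at most $-2$ would force $P\ge2(p+1)$. So all nonzero weights are $\pm1$.

Every point of a negative line $m$ lies on a positive line. Thus at least $p+1$ positive lines meet $m$, and at most $P-(p+1)\le\nu-2$ miss it. In particular $\nu\ge2$.

The negative lines are pairwise skew. Indeed, suppose that two of them meet in a point $x$ and span a plane $\pi$. At least $p+1-2\nu$ positive lines meet both, and each passes through $x$ or lies in $\pi$. But at most $\nu+1$ positive lines pass through $x$, and at most $\nu+1$ lie in $\pi$. This contradicts $\nu\le p/1000$.

Suppose that $\nu=2$, with negative lines $m_1,m_2$. Then $P=p+1$ and $\delta=p-1$. Every positive line meets both $m_1$ and $m_2$, and each point of $m_1\cup m_2$ lies on exactly one positive line. The positive lines therefore define a bijection $m_1\to m_2$, and $H$ is of the second type.

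Suppose finally that $\nu\ge3$. Three negative lines determine a regulus $\cR$ on a hyperbolic quadric $Q$; let $\cR'$ be the opposite regulus. Any four negative lines have at least $p+1-4\nu\ge3$ common transversals. Hence all negative lines belong to $\cR$. Let $\mu$ be the number of lines of $\cR'$ that are not positive, and let $e$ be the number of positive lines outside $\cR'$. Then
\begin{equation}\label{eq:delta}
 \delta=p+1-\mu-\nu+e .
\end{equation}
The negative lines meet the nonpositive lines of $\cR'$ in $\mu\nu$ points. Each of these points lies on a positive line not contained in $Q$. Such a line contains at most two of the points, and at most one if $\mu=1$.

If $\mu=1$, then $e\ge\nu$ and \eqref{eq:delta} gives $\delta\ge p$, which is excluded. If $\mu\ge3$, then $e\ge\mu\nu/2$ and
\[
 \delta\ge p-1+\frac{(\mu-2)(\nu-2)}2>p-1,
\]
which is excluded as well. Thus $\mu\in\{0,2\}$. Both reguli partition $Q$, so the weighting $c+\one_{\cR}-\one_{\cR'}$ also represents $\one_H$. Its total negative weight is $\mu$, and the cases already treated apply to it.
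\end{proof}

\section{Concluding remarks}
The proof locates the source of the value $p-1$. The holes form an integer combination of lines, and a single negative line forces at least $p+1$ positive ones. Two negative lines can share these. Three or more lie on a quadric, and any further saving disappears on exchanging its reguli.

Three questions remain open here.
\begin{enumerate}
\item The constant $p_0$ obtained from the proof is extremely large, mainly because of the degree $s_0$ in Lemma~\ref{lem:block}. Is $p=7$ the only prime for which the bound $p^2-p+2$ fails?
\item Primality is used in Lemma~\ref{lem:power}, where the $(p-1)$st powers of linear forms span all forms of that degree. Our argument says nothing about proper prime powers. For square $q$, Baer subgeometries would have to be added to Theorem~\ref{thm:holes}.
\item For odd $n\ge5$ and large $p$, does every partial line spread of $\PG(n,p)$ of deficiency at most $p-2$ extend to a spread?
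\end{enumerate}

\end{document}
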